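\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FOR}{\mathrm{FOR}}
\newcommand{\FPR}{\mathrm{FPR}}
\newcommand{\NC}{\mathrm{NC}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Sym}{Sym}

\title{Rank Logic Captures Polynomial Time\\ on Structures with Bounded Color Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $q$, fixed-point logic with rank captures polynomial time on structures whose color classes have size at most $q$. This settles the problem of finding a natural logic for polynomial time on these structures; earlier results restricted the groups acting on the classes, for instance to abelian or dihedral ones. In fact, a canonical ordered copy is definable already in \emph{first-order} logic with rank operators for the primes $p\le q$. In particular, canonical labelings can be computed in $\NC^2$.

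The proof develops an idea of Barto, Hadek, and Zhuk, who found that higher levels of the $\Z_p$ relaxation of a constraint problem can follow computations in $\Z_{p^2}$ and in the dihedral group $\mathbf D_4$. We obtain a rounding theorem of this kind for every finite group. It also yields a definition, in rank logic, of the solvability of unordered linear systems over any fixed finite ring.
\end{abstract}

\section{Introduction}

A finite structure is \emph{$q$-bounded} if its elements are divided into color classes of size at most $q$ and the classes are linearly ordered. No order is given inside a class. For example, take a system of equations $x+y+z=c$ over $\Z_2$ with ordered variables. Replace every variable by a class of two elements, its possible values, and every equation by the four triples that satisfy it. Now forget which element of a class was $0$ and which was $1$. The result is a $2$-bounded structure, and it is isomorphic to the structure of the corresponding homogeneous system exactly when the equations are solvable.

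Bounded structures were the first success of group theory in isomorphism testing. For fixed $q$, both isomorphism~\cite{Bab79,FHL80} and canonization~\cite{BL83} take polynomial time. These algorithms choose generators and coset representatives, which a formula evaluated in an unordered structure cannot do. This matters for the question whether some logic \emph{captures polynomial time}, that is, defines precisely the polynomial-time properties. Fixed-point logic does so on ordered structures~\cite{Imm86,Var82}, which is the case $q=1$. Cai, F\"urer, and Immerman~\cite{CFI92} showed that it fails on structures like the one above, even when counting is added.

Which natural logic captures polynomial time on $q$-bounded structures? Abu Zaid, Gr\"adel, Grohe, and Pakusa~\cite{AGGP14} showed that Choiceless Polynomial Time (CPT) does when every color class has an abelian automorphism group. Lichter and Schweitzer~\cite{LS21} reached graphs with dihedral classes and recorded the general problem as open. Further progress in this direction was uncertain, and CPT has recently been separated from polynomial time on general structures~\cite{OAI26}. In this paper we solve the problem for all $q$, with no assumption on the groups. The only thing that has to be added to fixed-point logic with counting is linear algebra over prime fields.

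\subsection{Rank logic}

Rank logic was introduced by Dawar, Grohe, Holm, and Laubner~\cite{DGHL09}. It has an operator returning the rank, over $\Z_p$, of a definable matrix with unordered rows and columns. We write $\FOR$ for first-order logic with counting and rank operators, and $\FPR$ for its extension by fixed points.

It was known that $\FPR$ captures polynomial time on $2$-bounded structures, see~\cite{GP19}. On the other hand, Lichter~\cite{Lic23} proved that it does not capture polynomial time in general. His examples encode equations over the rings $\Z_{2^i}$ with growing $i$, so their color classes are unbounded.

Our main result, Theorem~\ref{thm:canon}, provides for every $q\ge2$ and every signature formulas of $\FOR$ that define an ordered copy of each $q$-bounded structure. Only the primes $p\le q$ are used. It follows that $\FPR$ captures polynomial time on these structures (Corollary~\ref{cor:capture}). By Lichter's theorem, the formulas have to depend on $q$.

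The absence of fixed points has an algorithmic consequence. Luks~\cite{Luk86} placed isomorphism of $q$-bounded graphs in $\NC$, and Arvind, Kurur, and Vijayaraghavan~\cite{AKV05} improved this to a logspace counting hierarchy inside $\NC^2$. We obtain canonical labelings in $\NC^2$ (Corollary~\ref{cor:NC}). We know of no earlier $\NC$ bound for canonization with general $q$.

\subsection{Cosets and relaxations}

A \emph{labeling} of a color class is a numbering of its elements. To canonize a structure, we restrict the labelings of its classes until all remaining choices produce the same ordered copy. The restrictions form a constraint satisfaction problem whose constraints are cosets in finite groups; this viewpoint is also taken in~\cite{BG17}. A formula cannot name a solution. It can, however, describe the \emph{projections} of the solution set to a bounded number of variables, and this is all we need.

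The $\ell$-th level of the $\Z_p$ relaxation assigns a number in $\Z_p$ to every allowed assignment of at most $\ell$ variables, subject to the usual equations between marginals. This is a definable linear system. By itself it is too weak. Lichter and Pago~\cite{LP25} showed that no fixed level decides isomorphism for all bounded color class graphs of a certain fixed class size, even over $\Z$. Without a bound on the classes, the stronger cohomological method of \'O Conghaile~\cite{OC22} fails as well~\cite{Gka26}.

Our rounding theorem, Theorem~\ref{thm:round}, describes a situation in which the relaxation is exact. Suppose that the allowed assignments are the true projections of the solution set. Then any solution of a sufficiently high level agrees, on level $k$, with a linear combination of true solutions. Thus the projections of a coset give access to its linear span. In Theorem~\ref{thm:impose} we use the span to compute the new projections after arbitrarily many constraints have been imposed. The two steps alternate a bounded number of times.

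\subsection{Carries}

The source of the rounding theorem is a recent discovery of Barto, Hadek, and Zhuk~\cite{BHZ26}. They represent a solution of a higher level by vectors over $\Z_p$, and round the vectors using polynomials of low degree. In this way the second level of the $\Z_2$ relaxation solves coset problems over $\mathbf D_4$, and the $p$-th level of the $\Z_p$ relaxation solves equations over $\Z_{p^2}$. The reason for the latter is that the carry in base $p$ is a binomial coefficient.

For instance, write $x_j\in\Z_4$ as $a_j+2b_j$ with bits $a_j,b_j$. Then $x_1+\dots+x_m=0$ holds in $\Z_4$ if and only if
\[
\sum_j a_j=0\qquad\text{and}\qquad \sum_j b_j+\sum_{j<l}a_ja_l=0\qquad\text{hold in }\Z_2 .
\]
The degree is two, however large $m$ is.

We apply this idea to a whole algorithm. If $\gamma_1,\dots,\gamma_m$ belong to a $p$-group acting on $s$ points, then the binomial theorem shows that the action of $\gamma_1^{n_1}\cdots\gamma_m^{n_m}$ has degree less than $s$ in the exponents. As a result, a layered version of Sims' sifting procedure~\cite{Sim70} is a polynomial map of bounded degree (Lemma~\ref{lem:sift}). This map does the rounding. It depends on many arbitrary choices, but it occurs only in the correctness proof, and no formula has to define it.

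The same lemma shows that solvability of linear systems over a fixed finite ring is definable in $\FOR$, with unordered variables and equations of any length (Corollary~\ref{cor:rings}). This answers, for fixed rings, a question from~\cite{DGHKP13}, see also~\cite{GP19}.

\subsection{Results, ideas, and questions}

The main result is the first-order canonization (Theorem~\ref{thm:canon}) and the capturing theorem that follows from it. It rests on the rounding theorem (Theorem~\ref{thm:round}) and on the definability of projections (Theorem~\ref{thm:impose}).

Besides the idea from~\cite{BHZ26}, we borrow two others. Treating many primitive groups at once, according to their socles, is the strategy of the parallel algorithms in~\cite{Luk86,AKV05}. Fixing a partial assignment before solving a relaxation is the principle of singleton algorithms and of~\cite{OC22}. The new point is that projections of bounded arity can replace the generating sets on which the parallel algorithms operate.

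We made no effort to optimize the number of variables, and its true growth with $q$ remains to be determined. It would also be interesting to find a natural logic for graphs of bounded degree, where the relevant groups have long orbits and our degree bounds no longer apply.

\section{Preliminaries}

All structures and groups are finite, and $[n]=\{1,\dots,n\}$.

\begin{defin}[Bounded structure]
A relational structure is \emph{$q$-bounded} if a distinguished binary relation is a total preorder whose equivalence classes, the \emph{color classes}, have size at most $q$.
\end{defin}

We use the logics as defined in~\cite{GP19}. First-order logic with counting has a second sort for natural numbers, with arithmetic, polynomially bounded quantifiers, and counting terms. For a set $\Omega$ of primes, $\FOR_\Omega$ adds terms for the rank over $\Z_p$, $p\in\Omega$, of a definable matrix indexed by tuples. The logic $\FPR_\Omega$ further adds inflationary fixed points. We always assume $2\in\Omega$. \emph{Definable} means defined by a formula of $\FOR_\Omega$ that is the same for all structures, and all values of the parameters, under consideration.

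We use rank only to test solvability of linear systems, by comparing the ranks of the matrix and the augmented matrix. In particular, connectivity in a definable undirected graph is definable. Indeed, $v$ and $v'$ are disconnected if and only if the equations $z_v=0$, $z_{v'}=1$, and $z_a=z_b$ for all edges $ab$ are solvable over $\Z_2$.

\begin{defin}[Coset]
Let $I$ be a finite set of \emph{variables} and, for $i\in I$, let $G_i$ be a group acting regularly on a set $L_i$. A \emph{coset} in $\prod_i L_i$ is either the empty set or an orbit $X$ of a subgroup $H\le\prod_iG_i$. In the latter case $H$ is determined by $X$ and is called the \emph{group of $X$}.

For $T\subseteq I$, the projections to $T$ are denoted $x_T$, $X_T$, $H_T$, and the kernel of $H\to H_T$ is denoted $N_T$. The coset $X$ is \emph{decomposable} if it contains every $x$ such that $x_T\in X_T$ whenever $|T|\le2$.
\end{defin}

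Intersections and projections of cosets are cosets. A subgroup of $\prod_iG_i$ is a coset, with $G_i$ acting on itself from the left. Choosing a point of $X$ identifies each $L_i$ with $G_i$ and $X$ with $H$. Hence $X$ is decomposable if and only if $H$ is.

For a finite set $Y$, let $\Z_p[Y]$ be the space of formal linear combinations of its elements. Maps between sets are extended linearly.

\begin{defin}[Level] \label{def:level}
A \emph{level-$\ell$ solution} for $X$ over $\Z_p$ is a family of elements $\mu_T\in\Z_p[X_T]$, indexed by the sets $T\subseteq I$ with $|T|\le\ell$, such that $\mu_T$ projects to $\mu_S$ whenever $S\subseteq T$.
\end{defin}

It is convenient not to require that the coefficients sum to $1$.

Finally, we need two facts about groups. A \emph{chief factor} of $H$ is a minimal normal subgroup $F=M/N$ of a quotient $H/N$. It is \emph{between} $E$ and $D$ if $E\le N$ and $M\le D$. Chief factors of $H/E$ are identified with those between $E$ and $H$. Two chief factors are \emph{equivalent} if some isomorphism between them commutes with conjugation by $H$. Equivalent factors have the same centralizer $C_H(F)$. They also have the same subgroup
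\[
J(F)=M\,C_H(F)
\]
of elements that induce inner automorphisms of $F$.

\begin{lem} \label{lem:chief}
Let $D,K_1,\dots,K_m$ be normal subgroups of $H$, and let $K=\bigcap_jK_j$.
\begin{enumerate}
\item[(a)] Every chief factor between $D\cap K$ and $D$ is equivalent to one between $K_j$ and $DK_j$ for some $j$.
\item[(b)] Let $E\le D$ be normal in $H$. If no chief factor between $E$ and $D$ is equivalent to a chief factor of any $H/K_j$, then $D=E(D\cap K)$.
\end{enumerate}
\end{lem}
\begin{proof}
The $j$-th quotient of the series $D\ge D\cap K_1\ge D\cap K_1\cap K_2\ge\cdots$ is $H$-isomorphic to a normal subgroup of $H/K_j$ contained in $DK_j/K_j$. So (a) follows from the Jordan--H\"older theorem for groups with operators. If (b) failed, a chief factor between $E(D\cap K)$ and $D$ would contradict (a).
\end{proof}

\begin{lem}[{\cite[Theorem 4.3B]{DM96}}] \label{lem:prim}
A nontrivial primitive permutation group is of one of the following kinds.
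\begin{enumerate}
\item[(I)] It has a unique minimal normal subgroup, which is an elementary abelian $p$-group, is regular, and equals its own centralizer.
\item[(II)] It has a unique minimal normal subgroup, which has trivial centralizer.
\item[(III)] It has exactly two minimal normal subgroups. Both are nonabelian and regular, and each is the centralizer of the other.
\end{enumerate}
\end{lem}

In all three cases, the product of a minimal normal subgroup with its centralizer is the \emph{socle}, the subgroup generated by all minimal normal subgroups.

\section{Rounding higher levels} \label{sec:round}

We fix a prime $p$. No logic is involved in the following theorem or its proof.

\begin{thm} \label{thm:round}
For all $g$ and $k$ there is $\ell\ge k$ with the following property. Let $X$ be a decomposable coset with $|G_i|\le g$ for all $i$, and let $\mu$ be a level-$\ell$ solution for $X$ over $\Z_p$. Then some $\nu\in\Z_p[X]$ projects to $\mu_T$ for every $T$ with $|T|\le k$.
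\end{thm}

\subsection{Identities}

We prove a dual statement. A function on a finite product of finite sets is \emph{$k$-ary} if it depends on at most $k$ coordinates. A function with values in $\Z_p$ has \emph{degree at most $k$} if it is a sum of $k$-ary functions. An \emph{identity} of a subset $Y$ of the product is a $\Z_p$-valued function on the product that vanishes on $Y$.

\begin{defin}
A class $\cY$ of nonempty subsets of finite products is \emph{good} if for every $k$ there is $\ell$ such that, for all $Y\in\cY$, every identity of $Y$ of degree at most $k$ is a sum of $\ell$-ary identities of $Y$.
\end{defin}

The class of full products is trivially good. Call $Y$ a \emph{$c$-retract} of $Y'$ if there are maps $\alpha,\beta$ between the two ambient products, all of whose output coordinates are $c$-ary, such that $\alpha(Y)\subseteq Y'$, $\beta(Y')\subseteq Y$, and $\beta\alpha(y)=y$ for $y\in Y$.

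\begin{lem} \label{lem:closure}
Let $\cY$ and $\cY'$ be good and let $c\ge1$. Then the products $Y\times Y'$ with $Y\in\cY$, $Y'\in\cY'$ form a good class, and so do the $c$-retracts of members of $\cY'$.
\end{lem}
\begin{proof}
Let $P,P'$ be the spaces of functions of degree at most $k$ on the ambient products of $Y,Y'$, and let $E,E'$ be their subspaces of identities. An identity of $Y\times Y'$ of degree at most $k$ belongs to $P\otimes P'$ and lies in the kernel of the tensor product of the two restriction maps. This kernel is $E\otimes P'+P\otimes E'$, which consists of sums of $(\ell+k)$-ary identities.

Now let $Y$ be a $c$-retract of $Y'$, and let $f=\sum_Tf_T$ be an identity of $Y$ with $k$-ary summands. Then $f\beta$ is an identity of $Y'$ of degree at most $ck$. Write it as a sum of identities $h_j$ of bounded arity. In
\[
f=\sum_jh_j\alpha+\sum_T(f_T-f_T\beta\alpha),
\]
every summand has bounded arity and vanishes on $Y$.
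\end{proof}

In particular, it does not matter whether we regard $Y$ as a subset of its given ambient product or of $\prod_iY_i$.

\subsection{Sifting in $p$-groups}

A map $\Theta$ between products has \emph{degree at most $d$} if $\varphi\Theta$ has degree at most $d$ for every unary $\Z_p$-valued function $\varphi$. Functions of degree at most $k$ are spanned by products of $k$ unary functions. Therefore composition with $\Theta$ multiplies degrees by at most $d$.

The next lemma plays the role of the carry polynomial of~\cite{BHZ26}.

\begin{lem} \label{lem:sift}
Let a $p$-group $\Gamma$ act coordinatewise on products $Z=\prod_{a\in A}Z_a$ and $W$, all of whose factors have size at most $s$. Let $o\in Z$. There is a map $\sigma\colon Z\to\Gamma$ such that
\begin{itemize}
\item $\sigma(o)=1$, and $\sigma(z)z=o$ for every $z\in\Gamma o$;
\item the map $(z,w)\mapsto(\sigma(z)z,\sigma(z)w)$ has degree at most $s^c$, where $c=\lfloor\log_2s\rfloor$.
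\end{itemize}
\end{lem}
\begin{proof}
For each $a$, choose a chain $\Gamma=\Gamma_{a,0}\ge\dots\ge\Gamma_{a,c}$ that ends in the stabilizer of $o_a$, together with homomorphisms $\chi_{a,j}\colon\Gamma_{a,j}\to\Z_p$ with kernels $\Gamma_{a,j+1}$. This is possible since $\Gamma$ is a $p$-group and the stabilizer has index at most $s$. Define $\eta_{a,j}\colon Z_a\to\Z_p$ by $\eta_{a,j}(\gamma o_a)=\chi_{a,j}(\gamma)$ for $\gamma\in\Gamma_{a,j}$, and by zero elsewhere. Put $\Gamma_j=\bigcap_a\Gamma_{a,j}$.

Fix $j<c$. The $\chi_{a,j}$ combine to a homomorphism $\chi\colon\Gamma_j\to\Z_p^A$ with kernel $\Gamma_{j+1}$, and the $\eta_{a,j}$ combine to a map $\eta\colon Z\to\Z_p^A$. Choose $\gamma_1,\dots,\gamma_m\in\Gamma_j$ whose images form a basis of $\chi(\Gamma_j)$, and linear forms $\lambda_1,\dots,\lambda_m$ on $\Z_p^A$ dual to this basis. Let $n_t(z)\in\{0,\dots,p-1\}$ represent $-\lambda_t(\eta(z))$, and set
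\[
\tau_j(z)=\gamma_1^{n_1(z)}\cdots\gamma_m^{n_m(z)} .
\]
Then $\tau_j(o)=1$. If $z=\gamma o$ with $\gamma\in\Gamma_j$, then $\chi(\tau_j(z))=-\chi(\gamma)$, so $\tau_j(z)z\in\Gamma_{j+1}o$.

In the group algebra $\Z_p[\Gamma]$ we have
\begin{equation} \label{eq:binom}
\tau_j(z)=\sum_{0\le e_1,\dots,e_m<p}\binom{n_1(z)}{e_1}\cdots\binom{n_m(z)}{e_m}\,(\gamma_1-1)^{e_1}\cdots(\gamma_m-1)^{e_m}.
\end{equation}
The ideal generated by the elements $\gamma-1$ is nilpotent, because $\Gamma$ is a $p$-group. Its $s$-th power thus annihilates every module of dimension at most $s$. So when \eqref{eq:binom} acts on $\Z_p[U]$, for a factor $U$ of $Z$ or $W$, only the terms with $e_1+\dots+e_m<s$ contribute. Modulo $p$, each $n_t$ has degree at most $1$, and $\binom ne$ with $e<p$ is a polynomial of degree $e$ in $n$. Consequently $(z,u)\mapsto\varphi(\tau_j(z)u)$ has degree at most $s$ for every $\varphi\colon U\to\Z_p$.

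We have shown that $(z,w)\mapsto(\tau_j(z)z,\tau_j(z)w)$ has degree at most $s$. The composition of these maps for $j=0,\dots,c-1$ has the required form, since $\Gamma_co=\{o\}$.
\end{proof}

\begin{lem} \label{lem:pgroup}
For every $g$, the decomposable $p$-groups $P\le\prod_iP_i$ with $|P_i|\le g$ form a good class.
\end{lem}
\begin{proof}
Let $\Gamma=\prod_iP_i$. It acts on $W=\Gamma$ and on the product $Z$ of the sets of left cosets $\Gamma_T/P_T$, $|T|\le2$. Let $o=(P_T)_T$. By decomposability, the stabilizer of $o$ is $P$. Take $\sigma$ from Lemma~\ref{lem:sift} with $s=g^2$, and let $d=s^c$.

For an identity $f$ of $P$ of degree at most $k$, put $F(z,x)=f(\sigma(z)x)$. Then $F(o,x)=f(x)$. Moreover, $F(xo,x)=0$ for all $x\in\Gamma$, because $\sigma(xo)x$ stabilizes $o$. Write $F$ as a sum of $kd$-ary functions $F_S$. We get
\[
f(x)=\sum_S\bigl(F_S(o,x)-F_S(xo,x)\bigr),
\]
and each summand is a $2kd$-ary identity of $P$.
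\end{proof}

\subsection{Arbitrary groups}

Groups of order prime to $p$ need no decomposability assumption.

\begin{lem} \label{lem:coprime}
The groups $Q\le\prod_iQ_i$ of order prime to $p$ form a good class.
\end{lem}
\begin{proof}
We show that $\ell=2k$ works. Let $\mu\in\Z_p[\prod_iQ_i]$, viewed as a linear form on functions, vanish on all $2k$-ary identities of $Q$. Equivalently, its projection $\mu_T$ lies in $\Z_p[Q_T]$ whenever $|T|\le2k$. By linear duality, it suffices to prove that $\mu$ vanishes on all identities of degree at most $k$.

The $Q$-module $V=\bigoplus_{|T|\le k}\Z_p[Q_T]$ is semisimple by Maschke's theorem. Let $\mu$ act on its summands through left multiplication by $\mu_T$. On any two summands, indexed by $S$ and $T$, it acts as an element of $\Z_p[Q]$, namely as any preimage of $\mu_{S\cup T}$. Hence it commutes with all $Q$-endomorphisms of $V$. By the double centralizer theorem, it acts on $V$ as a single $\nu\in\Z_p[Q]$. Thus $\mu_T=\nu_T$ for $|T|\le k$, and the claim follows.
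\end{proof}

\begin{prop} \label{prop:good}
For every $g$, the decomposable groups $H\le\prod_iH_i$ with $|H_i|\le g$ form a good class.
\end{prop}
\begin{proof}
Suppose first that all projections $H_i$ are solvable, so that $H$ is solvable. By Hall's theorem, $H=QP$ for a Sylow $p$-subgroup $P$ and a subgroup $Q$ of order prime to $p$. Every element of $H_i$ is then uniquely a product of an element of $Q_i$ and an element of $P_i$. This gives a coordinatewise bijection that takes $H$ onto the set $Q\times P$, so $H$ is a $2$-retract of $Q\times P$.

The tuples $x$ with $x_T\in P_T$ for all $|T|\le2$ form a $p$-group containing $P$. It is contained in $H$, as $H$ is decomposable, and therefore equals $P$. So $P$ is decomposable, and Lemmas~\ref{lem:closure}, \ref{lem:pgroup}, and~\ref{lem:coprime} settle the solvable case.

We continue by induction on the largest order of a nonsolvable $H_i$. For every such projection $H_i$, choose a normal subgroup $C\ge N_i$ of $H$ that is maximal subject to $H/C$ being nonsolvable. Below, $C$ ranges over the distinct subgroups so chosen. None of them contains another.

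All proper quotients of $H/C$ are solvable. Hence $H/C$ has a unique minimal normal subgroup $S_C$, which is nonsolvable and has trivial centralizer. Let $M_C$ be minimal among the normal subgroups of $H$ not contained in $C$. Its image in $H/C$ contains $S_C$. For every normal subgroup $D$ of $H$,
\begin{equation} \label{eq:either}
M_C\le D\quad\text{or}\quad D\le C .
\end{equation}
Indeed, if $M_C\not\le D$, then $[M_C,D]\le M_C\cap D\le C$ by minimality, so $D$ centralizes $S_C$.

Let $B_C$ be the preimage in $H$ of the normalizer of a nontrivial Sylow subgroup of $S_C$. This is a proper subgroup containing $C$, and $H=M_CB_C$ by the Frattini argument. So $M_C$ is transitive on $Y_C=H/B_C$. By \eqref{eq:either}, it lies in every $C'\ne C$ and thus acts trivially on $Y_{C'}$. For $y\in Y=\prod_CY_C$, let $n(y)$ be the product, in a fixed order, of representatives $n_C(y_C)\in M_C\cap y_C$. Then $n(y)B_C=y_C$ for all $C$.

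Put $H'=\bigcap_CB_C$ and $y(x)=(xB_C)_C$. The maps
\[
x\mapsto\bigl(y(x),\,n(y(x))^{-1}x\bigr)\qquad\text{and}\qquad(y,h)\mapsto n(y)h
\]
are mutually inverse bijections between $H$ and $Y\times H'$. Each $y(x)_C$ is a function of a single coordinate $x_i$, because $B_C$ contains some $N_i$; this also extends the maps to the ambient products. The $i$-th coordinate of $n(y)$ depends only on those $y_C$ for which $M_C\not\le N_i$. By \eqref{eq:either} these $C$ contain $N_i$, so there are at most $2^g$ of them. Therefore $H$ is a $(2^g+1)$-retract of $Y\times H'$.

The set $Y$ is a full product. The group $H'$ is obtained from $H$ by conditions on single coordinates, so it is decomposable, and $H'_i<H_i$ whenever $H_i$ is nonsolvable. The induction hypothesis and Lemma~\ref{lem:closure} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
We may assume that $X$ is nonempty and identify it with its group. Take $\ell\ge k$ from Proposition~\ref{prop:good}.

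We first turn $\mu$ into a linear form; this step corresponds to the Gram representation in~\cite{BHZ26}. Consider the indicator functions of the conditions $x_S=y$, where $|S|\le\ell$ and no entry of $y$ is $1$. They form a basis of the functions of degree at most $\ell$, and those with $S\subseteq T$ form a basis of the functions of $x_T$. Let $\Lambda$ send such a basis element to the coefficient $\mu_S(y)$. Since the $\mu_T$ are compatible, $\Lambda(f)=\sum_y\mu_T(y)f(y)$ for every function $f$ of $x_T$ with $|T|\le\ell$.

Thus $\Lambda$ vanishes on the $\ell$-ary identities of $X$, and hence on all identities of degree at most $k$. So for $f$ of degree at most $k$, the value $\Lambda(f)$ depends only on $f|_X$. Any extension of this form to all functions on $X$ is the desired $\nu$.
\end{proof}

\subsection{Equations over rings}

Before going on, we record a direct application of Lemma~\ref{lem:sift}. A linear system $Ax=b$ over a fixed finite ring $R$ is given by its sets $I$ of rows and $I'$ of columns and, for each $r\in R$, the relations $A_{ij}=r$ and $b_i=r$.

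\begin{cor} \label{cor:rings}
For every finite ring $R$, solvability of linear systems over $R$ is definable in $\FOR_\Omega$, provided $\Omega$ contains the prime divisors of $|R|$.
\end{cor}
\begin{proof}
By the primary decomposition we may assume that $s=|R|$ is a power of $p$. The additive group $\Gamma=R^{I'}$ acts on $Z=R^I$ by $z\mapsto z+Ax$. Take $\sigma$ from Lemma~\ref{lem:sift} for $o=0$, let $d=s^c$, and let $S\subseteq\Gamma$ consist of the vectors with at most $s^d$ nonzero entries. We claim that $Ax=b$ is solvable if and only if some $\nu\in\Z_p[S]$ is sent to the single point $b_T$ by $x\mapsto(Ax)_T$, for all $|T|\le d$. This condition is a definable linear system over $\Z_p$.

$(\Rightarrow)$ Write a solution, in the group algebra, as $\prod_j(1+(\gamma_j-1))$, where $\gamma_j$ is supported on column $j$. In the expansion, products of more than $s^d$ factors $\gamma_j-1$ annihilate every $\Z_p[R^T]$. The remaining terms sum to a suitable $\nu$.

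$(\Leftarrow)$ For $i\in I$, the indicator function of $(\sigma(z)z)_i\ne0$ has degree at most $d$ and vanishes on the image of $A$. The existence of $\nu$ implies that it vanishes at $b$. Hence $\sigma(b)b=0$, that is, $b$ lies in the orbit of $0$.
\end{proof}

\section{Imposing constraints} \label{sec:impose}

In this section $I$ and the $L_i$ are definable sets of tuples, and the groups are given by the definable relation $\{(i,y,\gamma y,z,\gamma z)\mid y,z\in L_i,\ \gamma\in G_i\}$. We assume $|G_i|\le g$ for a constant $g$, and that $\Omega$ contains the prime divisors of all $|G_i|$.

\begin{defin}[Accessible coset]
A decomposable coset $X$, specified in each structure under consideration, is \emph{accessible} if for every $m\ge0$ the relation ``some $x\in X$ satisfies $x_{i_1}=y_1,\dots,x_{i_m}=y_m$'' is definable. The formula may depend on $m$.
\end{defin}

Let $X$ be accessible and let $|T|$ be bounded. Subsets of $X_T$, subgroups of $H_T$, and similar objects can be coded by tuples of bounded length that list them. An isomorphism-invariant property of boundedly many such objects is expressed by a finite disjunction of cases. We call such properties \emph{local}. They include the equality of normal subgroups of $H$ containing $N_T$, and the equivalence of chief factors of $H/N_T$. Furthermore, for each $\ell$ the linear system of Definition~\ref{def:level} is definable. We index its unknowns by tuples of pairs $(i,y)$ and add equations for permuting and repeating the pairs, as in the saturated power of~\cite{BHZ26}.

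A \emph{constraint} is a pair $a=(i(a),B_a)$, where $B_a$ is a coset in $L_{i(a)}$. For a set $\cB$ of constraints, let
\[
X[\cB]=\{x\in X\mid x_{i(a)}\in B_a\text{ for all }a\in\cB\}.
\]
If $X$ is a decomposable coset, then so is $X[\cB]$.

\begin{thm} \label{thm:impose}
If $X$ is accessible and $\cB$ is a definable set of constraints, then $X[\cB]$ is accessible.
\end{thm}

Emptiness of an accessible coset is definable (take $m=0$), and nothing remains to be done once a coset is empty. We omit this case from now on.

\subsection{Weights}

Let $H$ be the group of $X$. If $B_a\cap X_{i(a)}$ is empty, the constraint $a$ has \emph{weight} $0$. Otherwise the $H$-translates of this set form a partition $U_a$ of $X_{i(a)}$. Let $K_a\ge N_{i(a)}$ be the kernel of the action of $H$ on $U_a$. The \emph{type} of $a$ is the isomorphism type of the permutation group $H/K_a$, and the \emph{weight} of $a$ is its order. Both are local. The weight is $1$ exactly when $B_a\supseteq X_{i(a)}$. The type is nontrivial and primitive exactly when $B_a\cap X_{i(a)}$ is a maximal proper subcoset of $X_{i(a)}$.

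Suppose that we pass to a nonempty subcoset of $X$, with group $H'$. The subgroup $H'\cap K_a$ fixes all the new translates. Hence, for a constraint of positive weight,
\begin{equation} \label{eq:weight}
\text{the type is unchanged if $H'K_a=H$, and the weight decreases otherwise.}
\end{equation}

\subsection{Primitive constraints} \label{sec:primitive}

Throughout this subsection, $X$ is accessible, $\cB$ is definable, and all constraints in $\cB$ have the same primitive type $\Pi$, of order $w>1$.

Let $D_a/K_a$ be the socle of $H/K_a$. All $D_a$ have the same index in $H$, and this index is less than $w$. The minimal normal subgroups of $H/K_a$ will be called the \emph{factors of $a$}. By Lemma~\ref{lem:prim}, each factor $F$ of $a$ satisfies $J(F)=D_a$.

Two constraints are \emph{linked} if they have equivalent factors. This is a local property, so the connected \emph{components} of $\cB$ are definable. Linked constraints have the same $D_a$. For a component $\cC$, we denote this subgroup by $D_\cC$ and put $K_\cC=\bigcap_{a\in\cC}K_a$. Note that $K_\cC$ preserves $X[\cC]$.

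Our first lemma says that different components can be adjusted independently.

\begin{lem} \label{lem:indep}
Let $\cC$ be a component and let $N\le D_\cC$ be normal in $H$. Every element of $N$ is congruent modulo $K_\cC$ to an element of $N$ that lies in $K_b$ for all $b\in\cB\setminus\cC$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:chief}(a), every chief factor between $N\cap K_\cC$ and $N$ is equivalent to a factor $F$ of some $a\in\cC$. By Lemma~\ref{lem:chief}(b), it suffices to show that $F$ is not equivalent to a chief factor of $H/K_b$ for $b\notin\cC$. Take a chief series through $D_b$. Its factors below $D_b$ are excluded, since $a$ and $b$ are not linked. For a factor $F'$ above $D_b$, the subgroup $J(F')$ properly contains $D_b$, so it is larger than $J(F)=D_a$.
\end{proof}

If $\Pi$ is of kind (III), we also regard each constraint $a$ as an edge of a graph. Its two \emph{ends} are the normal subgroups $C,C'$ of $H$ such that $C/K_a$ and $C'/K_a$ are the factors of $a$. All ends have the same index, which is less than $w$. The chief factor $D_a/C$ is equivalent to $C'/K_a$, so its centralizer is $C$. It is therefore the only minimal normal subgroup of $H/C$. In particular, $D_a$ is determined by $C$, and we write $D_C$ for it. Linked constraints share an end, because the ends are the centralizers of the factors.

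\begin{lem} \label{lem:edges}
Let $\Pi$ be of kind (III).
\begin{enumerate}
\item[(a)] Let $a$ have ends $C,C'$. Every $C$-orbit and every $C'$-orbit on $X$ contains exactly one $K_a$-orbit that satisfies $a$. This matches the $C$-orbits bijectively with the $C'$-orbits, and $x$ satisfies $a$ if and only if $Cx$ is matched with $C'x$.
\item[(b)] Let $N$ be normal in $H$, and let $h_C\in N\cap D_C$ be given for every end $C$. Then some $h\in N$ satisfies $hC=h_CC$ for all $C$.
\end{enumerate}
\end{lem}
\begin{proof}
The first claim in (a) holds since $C/K_a$ and $C'/K_a$ are regular on $U_a$. The last one follows since $C\cap C'=K_a$, so that a $C$-orbit and a $C'$-orbit share at most one $K_a$-orbit.

For (b), a chief factor between $N\cap C$ and $N\cap D_C$ is equivalent to $D_C/C$ and has centralizer $C$. For any other end $C''$, a chief factor of $H/C''$ is centralized by $C''\not\le C$. By Lemma~\ref{lem:chief}(b), we can change $h_C$ modulo $N\cap C$ so that it lies in all other ends. Let $h$ be the product of these elements.
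\end{proof}

We now use the rounding theorem to handle one component.

\begin{lem} \label{lem:one}
For a component $\cC$, the coset $X[\cC]$ is accessible, with any $a\in\cC$ as a parameter.
\end{lem}
\begin{proof}
We have to express $t\in X[\cC]_T$ for $t\in X_T$ and bounded $|T|$. By enlarging $T$ and projecting afterwards, we may assume $i(a)\in T$. Then $N_T\le K_a\le D_\cC$. Let $p$ be the prime from Lemma~\ref{lem:prim} for kind (I), and $p=2$ otherwise. Take $\ell$ from Theorem~\ref{thm:round} for $k=|T|+1$. Consider the definable linear system asking for a level-$\ell$ solution $\mu$ for $X$ over $\Z_p$ such that
\[
\mu_T(t)=1,\qquad \mu_{T\cup\{i(b)\}}(y)=0\quad\text{whenever $b\in\cC$, $y_T=t$, and $y_{i(b)}\notin B_b$.}
\]
A point of $X[\cC]$ extending $t$ gives a solution. We show that, conversely, a solution yields such a point.

Apply Theorem~\ref{thm:round}, and discard from the resulting combination all points outside the $N_T$-orbit $X^t=\{x\in X\mid x_T=t\}$. We obtain $\nu\in\Z_p[X^t]$ with coefficients summing to $1$, whose projection to $i(b)$ is supported in $B_b$ for every $b\in\cC$. Let $u_b\colon X\to U_b$ send $x$ to the translate containing $x_{i(b)}$. Then $u_b$ sends $\nu$ to the single point $o_b=B_b\cap X_{i(b)}$ of $U_b$.

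\emph{Kind (I).} Each $U_b$ is an affine space over $\Z_p$ with translation group $D_\cC/K_b$. The image of $X^t$ under $u=(u_b)_{b\in\cC}$ is an orbit of a group of translations, hence an affine subspace. It therefore contains the affine combination $\sum_x\nu(x)u(x)=(o_b)_{b\in\cC}$.

\emph{Kind (II).} The centralizer of the factor of $b$ is $K_b$, so $K_b=K_a$ for all $b\in\cC$. Thus every $u_b$ is constant on $X^t$, and its value must be $o_b$.

\emph{Kind (III).} For an end $C$ occurring in $\cC$, let $\nu_C$ be the image of $\nu$ on the set of $C$-orbits. The image of $\nu$ on the $K_b$-orbits is supported on those that satisfy $b$. Hence, for the ends $C,C'$ of $b$, the matching of Lemma~\ref{lem:edges}(a) carries $\nu_C$ to $\nu_{C'}$. If $C$ is an end of $a$, then $X^t$ lies in one $C$-orbit, so $\nu_C$ is a single orbit. By connectivity, every $\nu_C$ is a single orbit, and these orbits are matched along all edges of $\cC$. Each of them meets $X^t$. Fixing $x\in X^t$, we can write $\nu_C=Ch_Cx$ with $h_C\in N_T$. Put $h_C=1$ for the remaining ends. Lemma~\ref{lem:edges}(b) gives $h\in N_T$ such that $hx$ lies in all the orbits $\nu_C$. Then $hx\in X^t\cap X[\cC]$.
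\end{proof}

It remains to combine the components. For $a\in\cC$, let $a^+$ be the constraint on $i(a)$ with coset $D_\cC\,X[\cC]_{i(a)}$. These constraints are definable by Lemma~\ref{lem:one}. Their weights are less than $w$, since $D_\cC$ fixes all their translates. Let $X^+$ be obtained from $X$ by imposing all of them. As $N_{i(a)}\le D_\cC$, we have
\[
X[\cB]\ \subseteq\ X^+=\bigcap_\cC D_\cC\,X[\cC].
\]

\begin{lem} \label{lem:combine}
If $X^+$ is accessible, then so is $X[\cB]$.
\end{lem}
\begin{proof}
We claim that $t\in X[\cB]_T$ if and only if the following holds: for every $S\supseteq T$ with $|S|\le|T|(1+\log_2g)$, the tuple $t$ extends to some $t'\in X^+_S$ that belongs to $X[\cC]_S$ for all components $\cC$. This condition is definable by Lemma~\ref{lem:one}, and it is clearly necessary.

For sufficiency, call a component \emph{near} if a factor of one of its constraints is equivalent to a chief factor of $H/N_T$. This group has order at most $g^{|T|}$, and different components have no equivalent factors. So at most $|T|\log_2g$ components are near. Let $S$ consist of $T$ and one variable $i(a)$, $a\in\cC$, for each near $\cC$. Take the corresponding $t'$ and a point $x\in X^+$ extending it.

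For every component $\cC$ there is $h_\cC\in D_\cC\cap N_T$ with $h_\cC x\in X[\cC]$. If $\cC$ is near, this follows from $t'\in X[\cC]_S$ and $N_S\le D_\cC\cap N_T$. Otherwise Lemma~\ref{lem:chief} gives $D_\cC=K_\cC(D_\cC\cap N_T)$, and it follows from $x\in D_\cC X[\cC]$.

By Lemma~\ref{lem:indep}, we may take $h_\cC\in K_b$ for all $b\notin\cC$. The product $h$ of all $h_\cC$ then lies in $N_T$ and is congruent to $h_\cC$ modulo $K_\cC$ for each $\cC$. Hence $hx\in X[\cB]$ extends $t$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:impose}}

All weights are at most $g$. We prove by induction on $w$ that the theorem holds, for all accessible cosets, when the weights are at most $w$. For $w=1$, the coset $X[\cB]$ is empty if some weight is $0$, and equals $X$ otherwise.

Let $w>1$. If all constraints have the same primitive type of order $w$, then $X^+$ is accessible by the induction hypothesis, and Lemma~\ref{lem:combine} applies.

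In general, let $\cB^*$ consist of the constraints $(i(a),B)$, where $a\in\cB$ has weight $w$ and $B$ is any maximal proper subcoset of $X_{i(a)}$ containing $B_a\cap X_{i(a)}$. Such a constraint is primitive, and its kernel contains $K_a$. First impose the members of $\cB^*$ of weight less than $w$, using the induction hypothesis. Then go through the finitely many primitive types $\Pi$ of order $w$, and impose the members of $\cB^*$ whose type relative to the current coset is $\Pi$. We arrive at an accessible coset $X'$ with $X[\cB]\subseteq X'\subseteq X$. Let $H'$ be its group.

Suppose that some $a\in\cB$ still has weight $w$, and let $b\in\cB^*$ be derived from $a$. By \eqref{eq:weight} we have $H'K_a=H$, and so $H'K_b=H$. Thus $b$ has kept its original nontrivial type throughout. But then $b$ was imposed at some step, after which its weight was $1$. This contradiction shows that all weights relative to $X'$ are less than $w$. By the induction hypothesis, $X'[\cB]=X[\cB]$ is accessible. \qed

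\section{Canonization} \label{sec:canon}

\begin{thm} \label{thm:canon}
Fix a finite relational signature and $q\ge2$, and let $\Omega$ be the set of primes $p\le q$. There are formulas of $\FOR_\Omega$, with only numeric free variables, that define in every $q$-bounded structure $\mathbb A$ a structure on $\{1,\dots,|A|\}$ isomorphic to $\mathbb A$.
\end{thm}

Since formulas are invariant under isomorphisms, isomorphic structures receive the same copy.

\subsection{Labelings and patterns}

Let $V_1,\dots,V_n$ be the color classes in their order, and let $r$ be the largest arity in the signature. A \emph{labeling} of $V_j$ is a bijection $V_j\to[|V_j|]$. We code it by the $q$-tuple that lists $V_j$ in this order, with the last entry repeated if necessary. The group $\Sym(|V_j|)$ acts regularly on the labelings.

The variables are the tuples $i=(j_1,\dots,j_r)\in[n]^r$, ordered lexicographically. The set $L_i$ consists of the $r$-tuples of labelings of $V_{j_1},\dots,V_{j_r}$, and $G_i$ is the corresponding product of symmetric groups. The assumptions of Section~\ref{sec:impose} hold with $g=(q!)^r$. Let $X^0$ consist of the points in which all labelings of the same class coincide. This is a nonempty accessible coset, and its points correspond to the choices of one labeling for every class.

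The elements of $G_i$ are coded by numbers. If $X$ is nonempty and accessible, then its group $H$ is an accessible coset in $\prod_iG_i$, because $H_T$ is the setwise stabilizer of $X_T$.

\begin{defin}[Pattern]
A \emph{pattern} on $X$ at the variable $i$ is a function from $X_i$ to a fixed finite set of numbers whose fibers are permuted by $H_i$. Its nonempty fibers are the translates of one coset. The \emph{weight} and \emph{type} of the pattern are those of any such fiber, regarded as a constraint.
\end{defin}

We consider definable families with at most one pattern at each variable. Patterns restrict to patterns on nonempty subcosets. The aim is to make them constant, and we begin by lowering their weights.

\begin{lem} \label{lem:pivot}
Let $X$ be nonempty and accessible, with a definable family of patterns that all have the same primitive type $\Pi$ of order $w>1$. Then there is a n<br>onempty accessible $X'\subseteq X$ on which all of them have weight less than $w$.
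\end{lem}
\begin{proof}
Replace each pattern by the constraint that it takes its least value. These constraints are linearly ordered by their variables, and we use the notation of Section~\ref{sec:primitive} for them. We will select a definable subset of \emph{pivots} and obtain $X'$ by imposing the pivots. Then $X'$ is accessible by Theorem~\ref{thm:impose}. Once we know that it is nonempty, we denote its group by $H'$.

\emph{Kinds (I) and (II).} Call $a$ a pivot if $K_{<a}=\bigcap_{b<a}K_b$ is not contained in $K_a$. The subgroup $K_{<a}$ arises from $H$ by imposing constraints. By Theorem~\ref{thm:impose}, applied with the parameter $a$, the pivots are definable. Induction along the order shows that the intersection of the kernels of the pivots is contained in every $K_a$.

For a pivot $a$, the normal subgroup $K_{<a}$ acts nontrivially, and hence transitively, on $U_a$. We can therefore satisfy the pivots in increasing order without disturbing the earlier ones. So $X'\ne\emptyset$.

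Let $v$ be the order of a point stabilizer in $\Pi$. For a pivot $b$, the index of $H'\cap K_b$ in $H'$ is at most $v$. Suppose that some $a$ retains weight $w$, so that $H'/(H'\cap K_a)\cong\Pi$. Let $F$ be the minimal normal subgroup of this quotient. By Lemma~\ref{lem:chief}(a) for $H'$, the factor $F$ is equivalent to a chief factor of $H'/(H'\cap K_b)$ for some pivot $b$. Consequently, in $H'$, the centralizer of $F$ has index at most $v$, and $J(F)$ has index less than $v$. But for kind (II) the former index is $w>v$, and for kind (I) the latter index is $|\Pi|/|F|=v$. This is a contradiction.

\emph{Kind (III).} Consider the graph whose edges are the constraints and whose vertices are their ends. Call an edge a pivot if its ends are not connected by smaller edges. The pivots are definable and form a spanning forest.

To see that $X'\ne\emptyset$, take $x\in X$ and a root in each tree. Assign to a root $C$ the orbit $Cx$, and propagate along the tree using the matchings of Lemma~\ref{lem:edges}(a). The subgroup $D_C$ is constant on each tree, and matched orbits intersect. So the orbit assigned to any vertex $C$ has the form $Ch_Cx$ with $h_C\in D_C$. Lemma~\ref{lem:edges}(b), with $N=H$, gives a point in all the assigned orbits, and this point is in $X'$.

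Let $b$ be a pivot with ends $C,C'$. The group $H'$ fixes a point of $U_b$, while $C/K_b$ and $C'/K_b$ are regular. Hence $H'\cap C=H'\cap K_b=H'\cap C'$. It follows that $H'\cap C$ is constant on each connected component. For an arbitrary edge $a$ with ends $C,C'$, we get $H'\cap K_a=H'\cap C\cap C'=H'\cap C$. The new weight of $a$ is thus at most $|H:C|<w$.
\end{proof}

\begin{prop} \label{prop:constant}
Let $X$ be nonempty and accessible, with a definable family of patterns. Then there is a nonempty accessible $X'\subseteq X$ on which all the patterns are constant.
\end{prop}
\begin{proof}
We use induction on a bound $w\le g$ for the weights. Patterns of weight $1$ are constant, so let $w>1$.

For each pattern $u$ of weight $w$, consider the invariant partitions of its set of values that are coarsest among those with at least two blocks. Take the first one in a fixed enumeration of partitions, and name each block by its least element. This defines a pattern $u^*$ of primitive type whose kernel contains that of $u$.

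By the induction hypothesis, we can make all $u^*$ of weight less than $w$ constant. Next, for each primitive type $\Pi$ of order $w$ in turn, we apply Lemma~\ref{lem:pivot} to those $u^*$ whose current type is $\Pi$. If some $u$ still had weight $w$ at the end, then $u^*$ would have kept its type throughout by \eqref{eq:weight}. However, one of the steps would then have lowered the weight of $u^*$. So all weights are now less than $w$, and the induction hypothesis applies again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:canon}]
Let $i=(j_1,\dots,j_r)$ and $y=(y_1,\dots,y_r)\in X^0_i$. Let $u_i(y)$ be a number coding, for every relation $R$ of $\mathbb A$ of arity $m$, the set
\[
\{(y_1(v_1),\dots,y_m(v_m))\mid(v_1,\dots,v_m)\in R\cap(V_{j_1}\times\dots\times V_{j_m})\}\subseteq[q]^m .
\]
These sets depend equivariantly on $y$, so $(u_i)_i$ is a definable family of patterns on $X^0$. Take $X'$ from Proposition~\ref{prop:constant}.

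A point of $X'$ provides a labeling $y_j$ of every class $V_j$, and so a bijection $A\to[|A|]$ that sends $v\in V_j$ to $|V_1|+\dots+|V_{j-1}|+y_j(v)$. The image of $\mathbb A$ under this bijection is determined, in a first-order way, by these partial sums and the values of the $u_i$. The sums are given by counting terms. The value of $u_i$ is the same for all points of $X'$, and it is definable from $X'_i$.
\end{proof}

\subsection{Consequences}

\begin{cor} \label{cor:capture}
Let $q\ge2$ and let $\Omega$ be the set of primes $p\le q$. An isomorphism-closed class of $q$-bounded structures is decidable in polynomial time if and only if it is definable in $\FPR_\Omega$.
\end{cor}
\begin{proof}
Sentences of $\FPR_\Omega$ can be evaluated in polynomial time. Conversely, by the Immerman--Vardi theorem~\cite{Imm86,Var82}, the ordered copies of the members of a polynomial-time class are defined by a sentence of fixed-point logic. Substitute into it the formulas from Theorem~\ref{thm:canon} and the order of the number sort, and add the first-order condition of being $q$-bounded.
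\end{proof}

Since rank entered only through linear systems, the corollary also holds for fixed-point logic with counting and solvability quantifiers~\cite{DGHKP13,GP19}.

\begin{cor} \label{cor:NC}
For a fixed signature and fixed $q$, a canonical form of a $q$-bounded structure, together with an isomorphism onto it, can be computed in $\NC^2$.
\end{cor}
\begin{proof}
A fixed formula of $\FOR_\Omega$ is evaluated in a constant number of rounds, each consisting of polynomially many independent counting or rank computations. Rank over $\Z_p$ is in $\NC^2$~\cite{Mul87}. This gives the canonical form.

To get the isomorphism, use the order in which the input is presented to number the elements of each $X'_i$. These numberings are definable patterns with singleton fibers. Proposition~\ref{prop:constant} then defines a single point of $X'$.
\end{proof}

\end{document}
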